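# Polynomial-size hitting sets and decodable codes for low-rank tensors of every order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct, in deterministic polynomial time and in every characteristic, a set of $n(dr)^{O(1)}$ points on which no nonzero tensor of order $d$, side $n$ and rank at most $r$ vanishes identically. This solves the problem of Forbes and Shpilka on black-box identity testing of depth-3 set-multilinear circuits. The best previous bounds had $\log\log r$ in the exponent. We also recover such a tensor in polynomial time from $n(dr)^{O(1)}$ fixed evaluations. This gives tensor-rank-metric codes over every finite field whose redundancy and syndrome-decoding time are polynomial in $n,d,r$. The main new tool is a sampling theorem for kernels of polynomial matrices, proved by combining lossless expansion with semistable reduction.

## 1. Introduction

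A *tensor* of order $d$ and side $n$ over a field $F$ is a $d$-linear form $T(x_1,\dots,x_d)$ with $x_j\in F^n$. Its *rank* is the least number of products of linear forms that sum to $T$. Evaluating $T$ at a point of $(F^n)^d$ is a *rank-one measurement*.

A set $H\subseteq(F^n)^d$ is a *hitting set* for rank $r$ if every nonzero tensor of rank at most $r$ is nonzero at some point of $H$. Equivalently, the tensors vanishing on $H$ form a code of minimum tensor-rank distance greater than $r$. Such a set is also a black-box identity test for depth-3 set-multilinear circuits with a known partition of the variables.

Over large fields, $O(dnr)$ generic points suffice. The problem studied by Forbes and Shpilka [FS12] is to construct polynomially many points explicitly, and to decode from them.

### Previous results

- Roth [Rot96] constructed tensor codes of order 3 with distance $\mu$ and redundancy at most $\binom{\mu}{2}n$. He generalized them to higher order and gave decoders for one and two errors.
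- Byrne, Couvreur and François [BCF26], the starting point of this work, gave polynomial-time decoders for related codes of every order. Their order-$d$ codes correcting $r$ errors have redundancy $n^d-n(n-2r)^{d-1}$.
- Forbes and Shpilka [FS12] obtained hitting sets and recovery with $dn\,r^{O(\log d)}$ measurements. Their construction takes time at least $n^d$. Quasipolynomial-time constructions followed in [ASS13, FS13].
- The best general bounds were $(ndr)^{O(\log\log r)}$ [FSS14, GKS17] and, in characteristic zero or large characteristic, $\mathrm{poly}(n,d,r^{\log\log r})$ [GG20]. The latter is still the bound used in the November 2026 paper [KST26].
- Polynomials with few linearly independent partial derivatives were recently given polynomial-size hitting sets in characteristic zero [B+26]. For tensors this yields size $\mathrm{poly}(n,2^d,r)$. Even a rank-one tensor has $2^d$ independent partial derivatives.
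- Recent work on noncommutative polynomials [Ope26, B+26, Lu26] substitutes matrices for the variables. It yields polynomially many linear measurements that detect low-rank tensors. These are not rank-one measurements, so they do not give hitting sets in the present sense.

### New results

For $S\subseteq[d]$, let $U_S(T)$ be the span of the forms in $x_S=(x_j)_{j\in S}$ obtained by substituting vectors for the other arguments. Its dimension is the rank of the corresponding flattening of $T$. Define
$$\operatorname{width}(T)=\max_{S\subseteq[d]}\dim U_S(T).$$
Width is at most border rank, and hence at most rank. Throughout, $n,d,r\ge2$.

**Theorem 1 (hitting sets).** There is an absolute constant $c$ with the following property. Let $F$ be any field, and suppose we are given $\gamma\in F^\times$ of multiplicative order at least $(ndr)^c$. Then one can construct deterministically, with $(ndr)^{O(1)}$ operations, a set $H\subseteq(F^n)^d$ with
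$$|H|\le n(dr)^c$$
such that every nonzero tensor of width at most $r$, over any extension of $F$, is nonzero at some point of $H$.

In characteristic zero, take $\gamma=2$. Some assumption on the field is necessary. Over $\mathbb F_2$ with $n=2$, each point hits at most a $(2/3)^d$ fraction of the rank-one tensors.

**Theorem 2 (recovery).** Under the same hypothesis, one can construct $n(dr)^c$ points from whose values every tensor $T$ of width at most $r$ over $F$ can be recovered. Construction and recovery are deterministic and use $(ndr)^{O(1)}$ operations. The output is a *tensor train*
$$T=A_1(x_1)A_2(x_2)\cdots A_d(x_d),$$
where each $A_j$ is a matrix of linear forms with at most $r$ rows and at most $r$ columns.

**Corollary 3 (codes).** For every prime power $q$ there is an explicit $\mathbb F_q$-linear code in $(\mathbb F_q^n)^{\otimes d}$ with minimum tensor-rank distance at least $2r+1$ and redundancy at most
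$$n(dr)^{O(1)}\lceil\log_q(ndr)\rceil.$$
Every error of rank at most $r$ can be computed from its syndrome with $(ndr)^{O(1)}$ operations, as a tensor train over an extension field.

The constant $c$ is large and has not been optimized. For a small fixed order such as $d=3$, the bounds of [Rot96, FS12] remain better. What is new is an exponent independent of all the parameters. We do not obtain polynomial-size hitting sets for general read-once oblivious branching programs, or for commutative ones of large individual degree.

### Outline

We first construct polynomially many points such that, for one of them, all but $O(\log(ndr))$ arguments of $T$ can be fixed to its coordinates without making $T$ zero. This is *rank concentration* in the sense of [ASS13]. Achieving it at polynomial cost for unbounded $n$ is the main difficulty, and it occupies Sections 3–5.

The key step is Theorem 4.2. It allows one parameter $t$ to be reused many times, with only a few fresh bits for each use. It is a linear-algebraic counterpart of the randomness recycling of Nisan and Zuckerman [NZ96].

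With logarithmically many arguments left, the space of partial derivatives is small. Section 6 finishes with a characteristic-free variant of the method of [B+26]. Section 7 gives the linear dependence on $n$ and the decoder.

## 2. Conventions and cited tools

Logarithms are to base 2 unless indicated otherwise, and $\mathbb E$ denotes the uniform average over a finite set. For an $F$-space $W$ and an extension $K/F$, write $W_K=W\otimes_FK$.

Our constructions depend only on $n,d,r,\gamma$. In proving that they hit, we may therefore enlarge the field, and **in Sections 3–6 we assume that $F$ is algebraically closed**. A set is *explicit* if it can be listed with $(ndr)^{O(1)}$ operations. Whenever we need polynomially many distinct nonzero field elements, we use powers of $\gamma$.

The following facts are immediate from the definition of width.

- Width is unchanged by field extension.
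- It does not increase when arguments are fixed or composed with linear maps.
- If $g\in U_S(T)$ and $S'\subseteq S$, then $U_{S'}(g)\subseteq U_{S'}(T)$. Hence $\operatorname{width}(g)\le\operatorname{width}(T)$.

We say that a form $g$ is *killed by $a$ at $j$* if substituting $x_j=a$ makes $g$ identically zero.

We use two standard constructions.

**Perfect hash families** [NSS95]. For $1\le k\le d$, one can list in time $2^{O(k)}d^{O(1)}$ a family of maps $[d]\to[k]$ such that every $k$-subset of $[d]$ is mapped bijectively by some member.

**Expander walks** [HLW06, Theorem 3.6 and Section 8]. For every perfect square $\ell_0$ there is an efficiently constructible regular multigraph on $\ell_0$ vertices, of absolute constant degree, with the following property. For $b\ge2$, a uniformly random walk with $b$ vertices stays inside any given set of at most $\ell_0/8$ vertices with probability at most $2^{-b}$. A fixed power of the Margulis graph has this property.

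## 3. Integer weights from lossless expansion

The first lemma is a version of the theorem of Kalev and Ta-Shma [KT22] that multiplicity codes are lossless expanders. We include their argument in the form we need.

**Lemma 3.1.** Let $m\ge1$, $h\ge2$, $M=6m$ and $D=Mmh$, and let $P>D$ be prime. For $y\in\mathbb F_P$, let $V_y\subseteq\mathbb F_P[X]_{<M}$ be the space of multiples of $(X-y)^m$. If $Z\subseteq\mathbb F_P[X]_{<M}$ and $D|Z|<h^m$, then on average over $y$ the set $Z$ meets at least $(1-D/P)|Z|$ cosets of $V_y$.

*Proof.* Assume $Z\neq\emptyset$. For $Q\in\mathbb F_P[Y_0,\dots,Y_{m-1}]$, write $Q[f]=Q(f,f',\dots,f^{(m-1)})$. If $\deg Q\le mh$, then $\deg Q[f]<D$.

There are $h^m>D|Z|$ monomials with individual degrees below $h$. So some nonzero $Q$ of total degree at most $mh$ satisfies $Q[f]=0$ for all $f\in Z$. Choose one of least total degree. It is not constant.

Let $Y_i$ be the last variable occurring in $Q$, and put $Q_i=\partial Q/\partial Y_i$. This is nonzero because $\deg Q<P$. By minimality, $Q_i[f]\ne0$ for some $f\in Z$.

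Suppose $g\in Z\setminus\{f\}$ lies in $f+V_y$. Then $g-f$ vanishes at $y$ to some order $k$ with $m\le k<M<P$. For $u\le i$, the derivative $(g-f)^{(u)}$ vanishes at $y$ to order exactly $k-u\ge1$. Taylor expansion gives
$$0=Q[g]-Q[f]\equiv Q_i[f]\,(g-f)^{(i)}\pmod{(X-y)^{k-i+1}}.$$
Hence $y$ is a root of $Q_i[f]$. So $f$ is the only element of $Z$ in its coset for all but at most $D$ values of $y$. Remove $f$ and use induction. ∎

We now transfer this expansion to the integers, so that it can be applied to exponents of a single variable.

**Lemma 3.2.** Given an integer $N\ge2$ and $0<\varepsilon\le1/2$, one can construct in time $(N/\varepsilon)^{O(1)}$ a set $Y$ of size $(\varepsilon^{-1}\log N)^{O(1)}$ and maps
$$w_y:\{0,\dots,N-1\}\to\mathbb Z\quad(y\in Y),\qquad |w_y(e)|\le(N/\varepsilon)^{O(1)},$$
with the following property. Define the $F$-linear map
$$\psi_y:F[\tau]_{<N}\to F[t,t^{-1}],\qquad \tau^e\mapsto t^{w_y(e)},$$
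and apply it entrywise to vectors and matrices. There are nonempty finite sets $\Phi_y,\Psi_y\subset\mathbb Z$ such that:

**(a)** $\Phi_y+w_y(e)\subseteq\Psi_y$ for all $e$, and $|\Phi_y|\ge(1-\varepsilon/2)|\Psi_y|$.

**(b)** If vectors $f_1,\dots,f_\rho$ with entries in $F[\tau]_{<N}$ are independent over $F(\tau)$, then the vectors $t^\varphi\psi_y(f_i)$, for $\varphi\in\Phi_y$ and $i\in[\rho]$, are independent over $F$.

**(c)** Let $z_1,\dots,z_R\in\mathbb Q$ with $R\le N$, repetitions allowed. There are sets $Z_y\subseteq\{z_1,\dots,z_R\}$ such that, for each $y$, the translates $z+\Psi_y$ with $z\in Z_y$ are pairwise disjoint, and
$$\mathbb E_y\,\#\{u:z_u\in Z_y\}\ge(1-\varepsilon/2)R.$$

*Proof.* Put
$$h=\lceil100(\log N+4)^2/\varepsilon\rceil,\qquad m=\lceil\log_hN\rceil+3,\qquad M=6m.$$
Take a prime $P\in[h^4,2h^4]$ and let $Y=\mathbb F_P$. Then $h\ge100m^2/\varepsilon$ and $Nh^3\le h^m\le Nh^4$. So Lemma 3.1 applies to all sets of size at most $N$, with $D/P\le\varepsilon/4$. Also $P^M\le h^{25m}=(N/\varepsilon)^{O(1)}$.

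Identify $\mathbb F_P[X]_{<M}$ with $\mathbb Z^M/P\mathbb Z^M$. Since $V_y$ has $P^m$ cosets, one coset contains at least $h^{6m}/P^m\ge h^m$ points of the box $\{0,\dots,h-1\}^M$. A rational affine subspace of dimension $k$ contains at most $h^k$ points of this box. So among the differences of these points there are linearly independent vectors $\lambda_{y,1},\dots,\lambda_{y,m}$. Their entries lie in $(-h,h)$, and they reduce into $V_y$. Enumerating the box finds them in the allowed time.

For $a\in\mathbb Z^m$ and $v\in\mathbb Z^M$, put
$$\lambda_y(a)=\sum_ia_i\lambda_{y,i},\qquad \kappa(v)=\sum_{i=0}^{M-1}v_iP^i.$$
If $0\le a_i<h^2+h$ for all $i$, the entries of $\lambda_y(a)$ have absolute value at most $B=2mh^3$. Since $2B<P$, the map $\kappa\lambda_y$ is injective on this box of vectors $a$.

Let $\Psi_y$ be the image of that box, and let $\Phi_y$ be the image of the smaller box $0\le a_i<h^2$. Set $w_y(e)=\kappa\lambda_y(\hat e)$, where $\hat e\in\{0,\dots,h-1\}^m$ lists the base-$h$ digits of $e$.

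*Property (a).* The inclusion is clear, and $|\Phi_y|/|\Psi_y|=(1+1/h)^{-m}\ge1-m/h$.

*Property (b).* In $f_i$, replace each $\tau^e$ by the monomial $\theta^{\hat e}$ in new variables $\theta_1,\dots,\theta_m$. Call the result $\tilde f_i$. These vectors specialize to the $f_i$ under $\theta_j=\tau^{h^{j-1}}$, so they are independent over $F(\theta)$. Hence the vectors $\theta^a\tilde f_i$, with $0\le a_j<h^2$, are independent over $F$. The substitution $\theta^a\mapsto t^{\kappa\lambda_y(a)}$ is injective on all the monomials that occur in them. This proves (b).

*Property (c).* For a shift $s\in\{0,\dots,P^M-1\}$, write uniquely
$$z_u+s=\beta_u+\kappa(v_u),\qquad v_u\in\{0,\dots,P-1\}^M,\quad \beta_u\in[0,1)+P^M\mathbb Z.$$
Call $z_u$ *interior* if all entries of $v_u$ lie in $[B,P-B)$. For random $s$ the vector $v_u$ is uniform. So $z_u$ fails to be interior with probability at most
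$$2MB/P\le24m^2/h\le\varepsilon/4.$$
Fix $s$ so that $z_u$ is interior for at least $(1-\varepsilon/4)R$ indices $u$.

For interior $z_u$, adding an element of $\Psi_y$ produces no carries. Thus, for interior values, $z_u+\Psi_y$ can meet $z_{u'}+\Psi_y$ only if
$$\beta_u=\beta_{u'}\quad\text{and}\quad v_u\equiv v_{u'}\pmod{V_y}.$$
This condition is an equivalence relation on the interior values. Form $Z_y$ by taking from each class one value of greatest multiplicity. The translates are then disjoint.

Let $Z^{(i)}$ be the set of interior values of multiplicity at least $i$. Then
$$\#\{u:z_u\in Z_y\}=\sum_{i\ge1}\#\{\text{classes meeting }Z^{(i)}\}.$$
Apply Lemma 3.1 to each $Z^{(i)}$, separately for each value of $\beta$. The average of the right side is at least $(1-\varepsilon/4)\sum_i|Z^{(i)}|\ge(1-\varepsilon/4)^2R$. ∎

## 4. A sampling theorem for kernels

We need a form of Langton's semistable reduction theorem [Lan75] for families of subspaces. We give a direct proof.

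**Lemma 4.1.** Let $K$ be a discretely valued field with valuation ring $\mathcal O$ and uniformizer $\pi$. Let $(I_\omega)_{\omega\in\Omega}$ be a finite family of subspaces of a nonzero finite-dimensional $K$-space $I$. Suppose that $\mathbb E_\omega\dim I_\omega=\mu\dim I$, and that
$$\mathbb E_\omega\dim\bigl(J\cap(I_\omega)_{\overline K}\bigr)\le\mu\dim J\qquad\text{for every subspace }J\subseteq I_{\overline K}.$$
Then there is an $\mathcal O$-lattice $\Lambda\subset I$ with the following property. Let $\bar I_\omega$ be the image of $\Lambda\cap I_\omega$ in $\bar I=\Lambda/\pi\Lambda$. Every linear map $\phi$ on $\bar I$ satisfies
$$\mathbb E_\omega\dim\phi(\bar I_\omega)\ge\mu\operatorname{rank}\phi.\tag{1}$$

*Proof.* In this proof, normalize the valuation by $\nu(\pi)=1$. Write $I=K^\rho$, and let the columns of $B_\omega$ be a basis of $I_\omega$.

For a matrix $B$ of full column rank, let $\nu(B)$ be the least valuation of a maximal minor, an empty minor being $1$. This is unchanged by left multiplication by $GL_\rho(\mathcal O)$. Define
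$$\Theta(g)=\mathbb E_\omega\,\nu(gB_\omega)-\mu\,\nu(\det g),\qquad g\in GL_\rho(K).$$

*The function $\Theta$ is bounded above.* Consider families $\mathbf S=(S_\omega)$ of subsets of $[\rho]$ with $|S_\omega|=\dim I_\omega$. Call $\mathbf S$ *balanced* if $\mathbb E_\omega|S_\omega\cap[i]|\le\mu i$ for all $i$. Equality holds automatically at $i=\rho$. Let $p_{\mathbf S}(k)$ be the product over $\omega$ of the minors of $kB_\omega$ on the rows $S_\omega$.

Given $k\in GL_\rho(\overline K)$, let $S_\omega$ be the set of indices $i$ at which $\dim(kI_\omega\cap\langle e_1,\dots,e_i\rangle)$ increases. This family is balanced by hypothesis. Putting each $kB_\omega$ in column echelon form shows that $p_{\mathbf S}(k)\ne0$.

So the polynomials $p_{\mathbf S}$, for balanced $\mathbf S$, have no common zero on $GL_\rho(\overline K)$. By the Nullstellensatz,
$$(\det k)^a=\sum_{\mathbf S\text{ balanced}}q_{\mathbf S}(k)\,p_{\mathbf S}(k)$$
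for some $a\ge1$ and some polynomials $q_{\mathbf S}$ over $K$. Choose $C$ so that all their coefficients have valuation at least $-C$. For $k\in GL_\rho(\mathcal O)$ the left side is a unit. Hence some balanced $\mathbf S$ has $\nu(p_{\mathbf S}(k))\le C$.

By Smith normal form, every $g$ can be written as $k'\operatorname{diag}(\pi^{z_1},\dots,\pi^{z_\rho})k$, with $k,k'\in GL_\rho(\mathcal O)$ and $z_1\ge\dots\ge z_\rho$. Use the family $\mathbf S$ just found for $k$, and sum by parts:
$$
\begin{aligned}
\Theta(g)&\le\frac C{|\Omega|}+\mathbb E_\omega\sum_{i\in S_\omega}z_i-\mu\sum_iz_i\\
&=\frac C{|\Omega|}+\sum_{i<\rho}(z_i-z_{i+1})\bigl(\mathbb E_\omega|S_\omega\cap[i]|-\mu i\bigr)\le\frac C{|\Omega|}.
\end{aligned}
$$

*A maximizer gives the lattice.* The values of $\Theta$ lie in $(\rho|\Omega|)^{-1}\mathbb Z$, so the maximum is attained. Change coordinates so that it is attained at the identity, and put $\Lambda=\mathcal O^\rho$. Changing the bases $B_\omega$ only adds a constant to $\Theta$. We may therefore take $B_\omega$ to be an $\mathcal O$-basis of $\Lambda\cap I_\omega$. Then the maximum is $\Theta(1)=0$.

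Let $\phi$ have rank $s$. After a change of coordinates in $GL_\rho(\mathcal O)$, it has the same kernel as the projection onto the first $s$ coordinates. Let $g$ multiply these coordinates by $\pi^{-1}$ and fix the others.

After invertible column operations over $\mathcal O$, all but $\dim\phi(\bar I_\omega)$ columns of $B_\omega$ have their first $s$ entries divisible by $\pi$. Hence $\nu(gB_\omega)\ge-\dim\phi(\bar I_\omega)$, and
$$0\ge\Theta(g)\ge-\mathbb E_\omega\dim\phi(\bar I_\omega)+\mu s.\qquad∎$$

In the next theorem, the hypothesis concerns only subspaces defined over $F$. The conclusion holds for subspaces that depend on $t$ in an arbitrary way. This is what allows $t$ to be reused.

**Theorem 4.2.** Take $N,\varepsilon,Y,\psi_y$ from Lemma 3.2. Let $(M_i)$ be a finite family of matrices with $r\le N$ columns and entries in $F[\tau]_{<N}$. Suppose that
$$\mathbb E_i\dim\bigl(W_{F(\tau)}\cap\ker M_i\bigr)\le\delta\dim W\qquad\text{for every subspace }W\subseteq F^r.$$
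Then
$$\mathbb E_{i,y}\dim\bigl(I\cap\ker\psi_y(M_i)\bigr)\le(\delta+\varepsilon)\dim I\qquad\text{for every subspace }I\subseteq F(t)^r.$$

*Proof.* For $\omega=(i,y)$, write $I_\omega=I\cap\ker\psi_y(M_i)$. Choose a nonzero subspace $I\subseteq\overline{F(t)}^{\,r}$ that maximizes
$$\mu=\frac{\mathbb E_\omega\dim I_\omega}{\dim I}.$$
This ratio takes finitely many values, so a maximizer exists. It suffices to prove $\mu\le\delta+\varepsilon$.

The space $I$ is defined over a finite extension $K$ of $F(t)$, and we regard it as a $K$-space. Extend the $t$-adic valuation to $K$, with $\nu(t)=1$. This valuation is discrete and has rational values. Its residue field is $F$, because $F$ is algebraically closed. By maximality of $\mu$, Lemma 4.1 applies and gives a lattice $\Lambda\subset I$.

*Step 1: a basis of constant linear forms.* Let $W\subseteq F^r$ be the smallest subspace with $I\subseteq W_K$, and put $R=\dim W$. By minimality, every nonzero $\xi\in W^*$ restricts to a nonzero form on $I$.

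Let $\nu(\xi)$ be the least valuation that $\xi$ takes on $\Lambda$. Dividing $\xi$ by the power of $\pi$ with that valuation and reducing modulo $\pi$ gives a nonzero form $\bar\xi$ on $\bar I$.

Choose a basis $\xi_1,\dots,\xi_R$ of $W^*$ adapted to the filtration by the subspaces $\{\xi:\nu(\xi)\ge z\}$. Put $z_u=\nu(\xi_u)$. For each value $z$, the forms $\bar\xi_u$ with $z_u=z$ are linearly independent. Together they define a linear map $\phi_z$ on $\bar I$ whose rank is the multiplicity of $z$ in the list $z_1,\dots,z_R$.

Take the sets $Z_y$ that Lemma 3.2(c) gives for this list. For $\omega=(i,y)$ and each $z\in Z_y$, choose $\dim\phi_z(\bar I_\omega)$ indices $u$ with $z_u=z$ whose forms $\bar\xi_u$ are independent on $\bar I_\omega$. Let $A_\omega$ be the set of all indices chosen for $\omega$. By (1) and (c),
$$\mathbb E_\omega|A_\omega|\ge\sum_z\mathbb E_\omega\dim\phi_z(\bar I_\omega)-\mathbb E_y\#\{u:z_u\notin Z_y\}\ge(\mu-\varepsilon/2)R.\tag{2}$$

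*Step 2: a dimension count.* Fix $\omega=(i,y)$, and consider the $F$-linear restriction map
$$\operatorname{res}:\bigoplus_{\varphi\in\Psi_y}t^\varphi W^*\longrightarrow\operatorname{Hom}_K(I_\omega,K).$$
Its domain has dimension $R|\Psi_y|$.

The forms $t^\varphi\xi_u$, with $\varphi\in\Psi_y$ and $u\in A_\omega$, have $F$-independent images. To see this, take a nontrivial linear combination and look at the terms for which $\varphi+z_u$ is least. Because the translates $z+\Psi_y$ are disjoint, these terms have the same $z_u$ and the same $\varphi$. After rescaling and reducing modulo $\pi$, the whole combination becomes a nontrivial combination of the corresponding $\bar\xi_u$. This is nonzero on $\bar I_\omega$ by the choice of $A_\omega$. Hence
$$\operatorname{rank}(\operatorname{res})\ge|A_\omega|\,|\Psi_y|.$$

Next let $\rho_i$ be the rank of $M_i$ on $W_{F(\tau)}$. Choose $\rho_i$ rows of $M_i$ whose restrictions $f_1,\dots,f_{\rho_i}$ to $W$ are independent over $F(\tau)$. By (a) and (b), the forms $t^\varphi\psi_y(f_j)$, with $\varphi\in\Phi_y$, are independent elements of the domain of $\operatorname{res}$. They vanish on $I_\omega$. Hence
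$$\dim\ker(\operatorname{res})\ge\rho_i|\Phi_y|.$$

Adding the two bounds and using (a) gives
$$|A_\omega|+(1-\varepsilon/2)\rho_i\le R.$$
By hypothesis, $\mathbb E_i\rho_i\ge(1-\delta)R$. Averaging over $\omega$ and using (2), we get
$$\mu-\varepsilon/2+(1-\varepsilon/2)(1-\delta)\le1.$$
Therefore $\mu\le\delta+\varepsilon$. ∎

## 5. Fixing all but logarithmically many arguments

Put $L=\max\{16,\lceil\log(ndr)\rceil\}$, so that $2^{O(L)}=(ndr)^{O(1)}$.

Let $\mathbf v(\tau)=(1,\tau,\tau^2,\dots)$, with length equal to the side of the forms under consideration. Substituting $x_j=\mathbf v(X_j)$ identifies multilinear forms with polynomials in the $X_j$. Under this identification, a form is killed by $\mathbf v(\alpha)$ at $j$ exactly when the polynomial vanishes at $X_j=\alpha$.

The next lemma supplies the hypothesis of Theorem 4.2. It is a variant of the known small-support property of generic shifts [ASS13, FGS18].

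**Lemma 5.1.** Let $W\subseteq F[X_1,\dots,X_\ell]$ have dimension $R\ge1$, and let $\alpha_1,\dots,\alpha_\ell$ be independent indeterminates. There are sets $E_1,\dots,E_R\subseteq[\ell]$, each of size at most $\log R$, such that for every $G\subseteq[\ell]$,
$$\dim\{g\in W_{F(\alpha)}: g|_{X_j=\alpha_j}=0\text{ for each }j\in G\}\le\#\{i:G\subseteq E_i\}.$$

*Proof.* Expand each nonzero $g\in W_{F(\alpha)}$ as $\sum_{e'}c_{e'}(\alpha)(X-\alpha)^{e'}$, and record the lexicographically least exponent that occurs. The set $\mathcal B$ of these exponents has exactly $R$ elements. Let the $E_i$ be their supports.

Suppose $g$ has least exponent $e$. Replace $\alpha_j$ by $\alpha_j+\eta$ in $g$, and expand as a power series in $\eta$. Since $W$ is defined over $F$, every coefficient lies in $W_{F(\alpha)}$.

The coefficient of $\eta^{e_j}$ involves only exponents $e'-u\mathbf 1_j$ with $e'\succeq e$ and $0\le u\le e_j$. Here $\mathbf 1_j$ is the $j$th unit vector. The least of these exponents is $e-e_j\mathbf 1_j$. It arises only from $(e',u)=(e,e_j)$, and its coefficient is $\pm c_e\ne0$.

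So $\mathcal B$ is closed under setting a coordinate to zero. It follows that $2^{|E_i|}\le R$.

Finally, if $g$ is divisible by $X_j-\alpha_j$ for all $j\in G$, then the support of its least exponent contains $G$. The dimension of a subspace equals the number of least exponents of its elements, which gives the inequality. ∎

We apply Theorem 4.2 twice. The first application reduces the side from $n$ to $L^{O(1)}$, except in $O(L)$ arguments.

**Proposition 5.2.** There are $p=L^{O(1)}$ and an explicit list of $n\times p$ matrices with the following property. For every nonzero $T$ of width at most $r$, there are a matrix $B$ in the list and a set $S\subseteq[d]$ with $|S|\le2L$ such that $T$ remains nonzero after the substitutions $x_j=Bx_j'$ for $j\notin S$.

*Proof.* Apply Lemma 3.2 with $N=\max(n,r)$ and $\varepsilon=1/2$. Let $B(t)$ have the columns $b_y=\psi_y(\mathbf v(\tau))$ for $y\in Y$, and put $p=|Y|$.

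Choose an inclusion-minimal $S\subseteq[d]$ such that some substitution $x_j=b_{y_j}$, for $j\notin S$, leaves a nonzero form $g\in U_S(T)_{F(t)}$. The set $[d]$ qualifies, so $S$ exists. By minimality, $g$ is killed by every $b_y$ at every $j\in S$.

Suppose $S\ne\emptyset$. For $j\in S$, let $M_j$ be the matrix of the substitution $x_j=\mathbf v(\tau)$ on $U_S(T)$. Lemma 5.1, with $G=\{j\}$, shows that the family $(M_j)_{j\in S}$ satisfies the hypothesis of Theorem 4.2 with $\delta=L/|S|$.

The matrix $\psi_y(M_j)$ represents the substitution $x_j=b_y$. So the line spanned by $g$ lies in all the kernels. Theorem 4.2 gives $1\le L/|S|+1/2$, that is, $|S|\le2L$.

Some coefficient of $g$ is a nonzero Laurent polynomial in $t$ whose exponents have absolute value at most $2^{O(L)}$. It therefore suffices to list $B(t_0)$ for $2^{O(L)}$ distinct nonzero values $t_0$. ∎

The second application treats about $\log L$ arguments at a time, at a cost of $O(1)$ fresh bits per argument.

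**Proposition 5.3.** For $p$ as above, there are $\ell=O(L)$ and an explicit set $\mathcal A\subseteq(F^p)^\ell$ with the following property. Let $U$ be any space of $\ell$-linear forms on $F^p$ with $\dim U\le r$. Then for some $a\in\mathcal A$,
$$\{g\in U: g\text{ is killed by }a_j\text{ at }j\text{ for every }j\in[\ell]\}=0.\tag{3}$$

*Proof.* Let $\ell_0$ be the least perfect square that is at least $8L$. Put
$$b=\lceil\log L\rceil\ge4,\qquad k=\lfloor2L/b\rfloor+1,\qquad \ell=\ell_0+kb,\qquad Q=bp2^b.$$
Apply Lemma 3.2 with $N=\max(r,pQ^b)$ and $\varepsilon=2^{-b}$. Since $\log(pQ^b)=O(b^2)=O(L)$, the weights have absolute value at most $2^{O(L)}$, and $|Y|=2^{O(b)}$.

*One round.* Fix $J\subseteq[\ell]$ with $|J|=\ell_0$. Identify $J$, in increasing order, with the vertex set of the expander from Section 2.

For a walk $G$ with $b$ vertices, let $j_1,\dots,j_s$ be the distinct vertices it visits. Let $M_G$ be the matrix on $U$ obtained by stacking the matrices of the $s$ separate substitutions
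$$x_{j_i}=\mathbf v(\tau^{Q^{i-1}}),\qquad i=1,\dots,s.$$
Its entries have degree below $N$.

Let $W\subseteq U$ have dimension $R\ge1$. First use the substitutions $x_{j_i}=\mathbf v(\alpha_i)$ instead, with independent indeterminates $\alpha_i$. The sets in Lemma 5.1 have size at most $L\le\ell_0/8$. By the expander property, the kernel on $W$ then has dimension at most $2^{-b}R$ on average over $G$.

Now substitute $\alpha_i=\alpha_{i-1}^Q$ successively for $i=s,s-1,\dots,2$, and put $\alpha_1=\tau$. Just before step $i$, all entries have degree below $p$ in $\alpha_{i-1}$.

Suppose step $i$ lowers the rank on $W$ from $\rho$ to $\rho-e$. Then a nonzero $\rho\times\rho$ minor is divisible by $(\alpha_i-\alpha_{i-1}^Q)^e$. Comparing degrees in $\alpha_{i-1}$ gives $eQ\le Rp$. The total loss of rank is therefore at most $bRp/Q=2^{-b}R$.

So the family $(M_G)$ satisfies the hypothesis of Theorem 4.2 with $\delta=2\cdot2^{-b}$. Hence, for **every** subspace $I\subseteq U_{F(t)}$, some pair $(G,y)$ satisfies
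$$\dim\bigl(I\cap\ker\psi_y(M_G)\bigr)\le3\cdot2^{-b}\dim I\le2^{-b/2}\dim I.\tag{4}$$
The kernel of $\psi_y(M_G)$ consists of the forms that are killed, at each $j_i$, by the vector
$$a_{j_i}(t)=\psi_y\bigl(\mathbf v(\tau^{Q^{i-1}})\bigr).$$

*Iteration.* Start with $I=U_{F(t)}$ and perform $k$ rounds. In each round:

1. Let $J$ be the first $\ell_0$ positions that have not yet been assigned a vector.
2. Choose $(G,y)$ satisfying (4), and assign the vectors $a_{j_i}(t)$.
3. Replace $I$ by $I\cap\ker\psi_y(M_G)$.

Enough positions are available, because each round uses at most $b$. At the end, $\dim I\le r2^{-kb/2}<1$. Assign the zero vector to the remaining positions. The resulting point $a(t)$ satisfies (3) over $F(t)$.

The point $a(t)$ is determined by the sequence of pairs $(G,y)$. The number of possible sequences is at most
$$\bigl(\ell_0\,2^{O(b)}|Y|\bigr)^k=2^{O(bk)}=2^{O(L)}.$$
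List all the corresponding points. This list does not depend on $U$.

Condition (3) over $F(t)$ is witnessed by a nonzero minor of size at most $r$. That minor is a Laurent polynomial whose exponents have absolute value at most $2^{O(L)}$. Evaluating every listed point at $2^{O(L)}$ distinct nonzero values of $t$ therefore gives $\mathcal A$. ∎

We combine the two propositions using hashing and interpolation, as in [FSS14].

**Theorem 5.4 (concentration).** There are $k_0=O(L)$ and an explicit set $\mathcal C\subseteq(F^n)^d$ with the following property. For every nonzero $T$ of width at most $r$, there are $a\in\mathcal C$ and $S\subseteq[d]$ with $|S|\le k_0$ such that $T(x_S,a_{[d]\setminus S})\neq0$.

*Proof.* Take $\ell$ and $\mathcal A$ from Proposition 5.3, and put $k_0=2L+\ell$. If $d<\ell$, take $\mathcal C=\{0\}$ and $S=[d]$.

Otherwise take a perfect hash family of maps $\chi:[d]\to[\ell]$. Interpolate a polynomial curve $\Gamma(u)\in(F[u]^p)^d$, of degree $2^{O(L)}$, through all the points $(a_{\chi(j)})_{j\in[d]}$ with $a\in\mathcal A$ and $\chi$ in the family. Let $\mathcal C$ consist of the points
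$$(B\Gamma_j(u_0))_{j\in[d]},$$
where $B$ runs over the list of Proposition 5.2 and $u_0$ runs over $d\deg\Gamma+1$ distinct values.

Given $T$, take $B$ and a set $S_1$ from Proposition 5.2. Put $x_j=Bx_j'$ outside $S_1$, and fix the arguments in $S_1$ so that the result $T'$ is nonzero. Then $T'$ has side $p$ and width at most $r$.

Choose an inclusion-minimal $S_2\subseteq[d]\setminus S_1$ such that substituting $x_j'=\Gamma_j(u)$ in $T'$ outside $S_2$ leaves a nonzero form $g$. Then $g$ is killed by $\Gamma_j(u)$ at every $j\in S_2$.

Suppose $|S_2|\ge\ell$, and choose an $\ell$-subset $S'\subseteq S_2$. Fix the arguments in $S_2\setminus S'$ to standard basis vectors so that $g$ stays nonzero. We obtain a nonzero element of $U_{S'}(T')_{F(u)}$ that is killed by $\Gamma_j(u)$ at every $j\in S'$.

However, some $\chi$ is bijective on $S'$. By Proposition 5.3, the linear system expressing these conditions has full column rank at one of the interpolation nodes. It therefore has full column rank over $F(u)$, which is a contradiction.

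So $S=S_1\cup S_2$ has size at most $k_0$, and $T$ stays nonzero when $x_j=B\Gamma_j(u)$ for $j\notin S$. The coefficients of the resulting form have degree at most $d\deg\Gamma$ in $u$. One of the values $u_0$ keeps it nonzero. ∎

## 6. The remaining arguments

In characteristic zero, hitting sets for polynomials with few partial derivatives are due to [B+26]. We adapt their argument to all characteristics by replacing differentiation with a multiplicative shift, as in the folded Wronskians of [FS12].

**Lemma 6.1.** Let $m\ge1$, $s\ge2$ and $\Delta=ms^2$, and suppose that $\gamma$ has order at least $m(\Delta+1)$. One can construct, with $\mathrm{poly}(m,s)$ operations, a set of at most $\Delta$ points in $F^m$ with the following property. It hits every nonzero multilinear polynomial $f$ whose partial derivatives of all orders, including $f$ itself, span a space $\mathcal D$ of dimension at most $s$.

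*Proof.* Let $K=F(z)$, and let $\sigma$ be its automorphism $z\mapsto\gamma z$. Put
$$\alpha_i=\gamma^{(i-1)(\Delta+1)},\qquad v=\Bigl(\frac1{z-\alpha_i}\Bigr)_{i\in[m]},\qquad p_h=\sum_{u=0}^{h-1}\sigma^uv.$$
The $\alpha_i$ are distinct. Moreover, $\gamma^u\alpha_i\ne\alpha_{i'}$ for all $i,i'$ whenever $1\le|u|\le\Delta$.

If $g$ is multilinear over $F$, multiplying $g(p_h)$ by $\prod_i\prod_{u<h}(\gamma^uz-\alpha_i)$ gives a polynomial of degree at most $mh$. It therefore suffices to show that $f(p_h)\ne0$ for some $0\le h<s$. We can then evaluate $p_0,\dots,p_{s-1}$ at $ms$ values of $z$ that avoid the poles.

Suppose instead that all these values vanish. Define
$$J_h=\{g\in\mathcal D_K:g(p_u)=0\text{ for }0\le u<h\}.$$
Since $\dim J_0\le s$ and $f\in J_s$, we have $J_h=J_{h+1}\ne0$ for some $h<s$.

Define $(Ag)(x)=\sigma^{-1}\bigl(g(x+v)\bigr)$, where $\sigma^{-1}$ acts on coefficients. A translate of a multilinear polynomial is a linear combination of its partial derivatives, so $A$ preserves $\mathcal D_K$. Since $p_{u+1}=v+\sigma p_u$, we have
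$$(Ag)(p_u)=\sigma^{-1}\bigl(g(p_{u+1})\bigr).$$
Thus $A$ maps $J_{h+1}$ into $J_h$, and so it preserves $J_h$.

Fix a graded monomial order. Let $g\in J_h$ be the unique monic element with least leading monomial. It is nonconstant, because $g(p_0)=0$. Since $Ag$ has the same leading term, $Ag=g$. In other words,
$$g(x+v)=(\sigma g)(x).\tag{5}$$

We next bound the degrees of the coefficients of $g$. Choose a monic basis $f_1,f_2,\dots$ of $\mathcal D$ with strictly increasing leading monomials. Then $g=f_e+\sum_{i<e}c_if_i$ for some $e$. The $c_i$ are the unique solution of the equations $g(p_u)=0$ for $u<h$.

After clearing denominators, this linear system has entries of degree at most $ms$ and fewer than $s$ unknowns. By Cramer's rule, every coefficient of $g$ is a quotient of polynomials of degree at most $\Delta$.

By (5), the top-degree coefficients of $g$ are fixed by $\sigma$. A nonconstant rational function $\varphi$ of degree at most $\Delta$ has $[K:F(\varphi)]\le\Delta$, so it cannot be fixed by an automorphism of order greater than $\Delta$. Hence the top-degree coefficients lie in $F$.

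Delete one variable from the leading monomial of $g$, and let $\beta(z)$ be the coefficient in $g$ of the resulting monomial. Comparing that coefficient on both sides of (5) gives
$$\beta(\gamma z)-\beta(z)=\sum_i\frac{\lambda_i}{z-\alpha_i},$$
where the $\lambda_i\in F$ are not all zero.

Choose $i$ with $\lambda_i\ne0$. Then $\beta$ has a pole at $\alpha_i$ or at $\gamma\alpha_i$. For $\zeta\notin\{\alpha_1,\dots,\alpha_m\}$, it has a pole at $\zeta$ if and only if it has one at $\gamma\zeta$.

In the first case, $\beta$ has poles at $\alpha_i,\gamma^{-1}\alpha_i,\dots,\gamma^{-\Delta}\alpha_i$. In the second, it has poles at $\gamma\alpha_i,\dots,\gamma^{\Delta+1}\alpha_i$. Either way it has $\Delta+1$ distinct poles, contradicting the degree bound. ∎

**Proposition 6.2.** There is an explicit hitting set of size $(ndr)^{O(1)}$ for tensors of width at most $r$.

*Proof.* Given $T$, take $a$ and $S$ from Theorem 5.4, and put $k=|S|$. If $k=0$, then $T(a)\ne0$. Otherwise choose, from a perfect hash family, a map $\chi:[d]\to[k]$ that is bijective on $S$.

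Let $f(x)$ be the coefficient of $y_1\cdots y_k$ in
$$T\bigl((a_j+y_{\chi(j)}x_j)_{j\in[d]}\bigr).$$
It is the sum of the forms $T(x_{S'},a_{[d]\setminus S'})$ over all sets $S'$ that $\chi$ maps bijectively onto $[k]$. These forms have disjoint sets of monomials, so $f\neq0$.

The polynomial $f$ is a $k$-linear form in the blocks of variables $(x_j)_{\chi(j)=i}$, for $i\in[k]$. As such it has width at most $r$. Indeed, for $J\subseteq[k]$, write $T$ as a sum of $r$ products across the cut defined by $\chi^{-1}(J)$. Extracting the coefficient in each factor expresses $f$ as a sum of $r$ products across the cut defined by $J$.

Every partial derivative of $f$ lies in one of the $2^k$ spaces $U_J(f)$. So the derivatives span a space of dimension at most $2^{k_0}r=(ndr)^{O(1)}$. Apply Lemma 6.1 with $m=dn$ and $s=2^{k_0}r$. It gives an explicit set, independent of $T$, that contains a point $\xi$ with $f(\xi)\ne0$.

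Let $T_k$ be the homogeneous part of degree $k$ of $T(a+x)$. For $J\subseteq[k]$, obtain $\xi^J$ from $\xi$ by setting $\xi_j=0$ whenever $\chi(j)\notin J$. Inclusion–exclusion gives
$$f(\xi)=\sum_{J\subseteq[k]}(-1)^{k-|J|}\,T_k(\xi^J).$$
So for some $J$, the polynomial $T(a+\lambda\xi^J)\in F[\lambda]$ is nonzero. Its degree is at most $d$.

The hitting set consists of $\mathcal C$ and all points $a+\lambda\xi^J$, over all choices of $a,k,\chi,\xi,J$ and $d+1$ values of $\lambda$. There are $(ndr)^{O(1)}$ such points. ∎

## 7. Linear dependence on $n$, recovery and codes

We use the following standard fact [GR08, FS12].

**Folded Wronskian.** Let $u_1,\dots,u_\rho\in F[z]$ be linearly independent, with degrees below the order of $\gamma$. Then
$$\det\bigl(u_i(\gamma^ez)\bigr)_{0\le e<\rho,\ i\in[\rho]}\ne0.$$
To see this, change basis so that the degrees are distinct. The leading coefficient is then a nonzero multiple of a nonzero Vandermonde determinant.

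### Proof of Theorem 1

Let $H_0$ be the set from Proposition 6.2 for order $d$, side $r$ and width $r$. It has size $(dr)^{O(1)}$, and it hits over every extension field.

Let $C(z)$ be the $n\times r$ matrix with columns $\mathbf v(\gamma^ez)$ for $0\le e<r$. By the folded Wronskian, composition with $C(z)$ is injective on each $U_{\{j\}}(T)_{F(z)}$. Since $T\in\bigotimes_jU_{\{j\}}(T)$, the tensor
$$T(C(z)x_1,\dots,C(z)x_d)$$
is nonzero whenever $T$ is. It has side $r$ and width at most $r$ over $F(z)$.

For $h\in H_0$, put $a^h(z)=(C(z)h_j)_{j\in[d]}$. Then $T(a^h(z))\ne0$ for some $h$. This polynomial has degree below $dn$. Evaluating each $a^h$ at $dn$ values of $z$ gives a hitting set of size at most $dn|H_0|$. ∎

### Proof of Theorem 2

For $j\in[d]$ and $h,h'\in H_0$, consider the bivariate polynomial
$$f_{j,h,h'}(y,z)=T\bigl(a^h_{<j}(z),\ \mathbf v(y),\ a^{h'}_{>j}(z)\bigr).$$
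For $0\le e<2r$, measure $f_{j,h,h'}(\gamma^ez,z)$ at $dn$ values of $z$. This takes at most $2rd^2n|H_0|^2$ evaluations of $T$, and it determines all these univariate polynomials. If they all vanish, then $T=0$ by the preceding proof. Assume otherwise.

*Recovering each bivariate polynomial.* This step is low-rank matrix recovery, as in [FS12]. We give a short argument. Write $f=f_{j,h,h'}$ as $\sum_{i=1}^\rho u_i(y)w_i(z)$ with $\rho$ minimal. Then $\rho\le\dim U_{\{j\}}(T)\le r$.

The measurements determine the matrix
$$G=\bigl(f(\gamma^ez,\gamma^{-e'}z)\bigr)_{0\le e\le r,\ 0\le e'<r}.$$
Apply the folded Wronskian to the $w_i$, with $\gamma^{-1}$ in place of $\gamma$. It shows that the column space of $G$ over $F(z)$ is spanned by the vectors $(u_i(\gamma^ez))_{0\le e\le r}$.

By the folded Wronskian again, a polynomial $u\in F[y]_{<n}$ lies in the span of the $u_i$ if and only if $(u(\gamma^ez))_{0\le e\le r}$ lies in this column space. Linear algebra therefore gives a basis of that span, which we may take as the $u_i$. The $w_i$ are then the unique solution of
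$$f(\gamma^ez,z)=\sum_iu_i(\gamma^ez)w_i(z),\qquad 0\le e<r.$$
We now know all the linear forms $T(a^h_{<j},x_j,a^{h'}_{>j})$ over $F(z)$.

*Assembling the tensor train.* We use the usual cross formula [OT10]. Fix $1\le j<d$, and let $g$ be a nonzero element of $U_{[j]}(T)_{F(z)}$. It has width at most $r$. It also lies in $\bigotimes_{i\le j}U_{\{i\}}(T)_{F(z)}$, so it stays nonzero when its arguments are composed with $C(z)$.

Multiply the composed form by nonzero linear forms in the other $d-j$ arguments. This does not increase its width, so $H_0$ hits the product. Hence $g$ is nonzero at some prefix $a^h_{\le j}$. The same argument applies to suffixes.

It follows that the known matrix
$$\bigl(T(a^h_{\le j},a^{h'}_{>j})\bigr)_{h,h'\in H_0}$$
has rank $\dim U_{[j]}(T)\le r$. Choose a list $P_j$ of prefixes and a list $Q_j$ of suffixes such that $N_j=T(P_j,Q_j)$ is an invertible submatrix of that size. Since $N_j$ has the full rank of the flattening,
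$$T(x_{\le j},x_{>j})=T(x_{\le j},Q_j)\,N_j^{-1}\,T(P_j,x_{>j}).$$
Applying this for $j=1,\dots,d-1$ in turn gives
$$T=T(x_1,Q_1)\,N_1^{-1}\,T(P_1,x_2,Q_2)\,N_2^{-1}\cdots N_{d-1}^{-1}\,T(P_{d-1},x_d).$$

Every factor is known. Specialize $z$ to a power of $\gamma$ at which no $\det N_j$ vanishes. This gives a tensor train over $F$. All the steps are linear algebra on matrices of polynomial size whose entries have polynomial degree in $z$. ∎

### Proof of Corollary 3

Put $B=\lceil(ndr)^c\rceil$, and let $e\ge1$ be least with $q^e>B$. If $e>1$, then $q^e\le B^2$, so $\mathbb F_{q^e}$ can be constructed by exhaustive search. This field contains an element of order at least $B$. Fewer than $B^2$ elements have smaller order, so one can be found by testing at most $B^2$ elements.

Take the points of Theorem 2 over $\mathbb F_{q^e}$. Let the code consist of all tensors over $\mathbb F_q$ that vanish at these points. Each point imposes at most $e$ linear conditions over $\mathbb F_q$, which gives the stated redundancy.

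The syndrome of a received word is the list of values of the error at these points. Theorem 2 recovers every error of rank at most $r$ from this list.

Finally, a codeword of rank at most $2r$ is a difference of two tensors of rank at most $r$ with the same syndrome. Those two tensors must be equal, so the codeword is zero. Hence the minimum distance is at least $2r+1$. ∎
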